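# The maximal-error capacity of arbitrarily varying channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the capacity of the discrete memoryless arbitrarily varying channel for deterministic codes and maximal error probability. It equals

$$\max_P\ \min\{I(P),\,C(G,P)\}.$$

Here $I(P)$ is the least mutual information that a jammer who knows the input can force, and $C(G,P)$ is the Shannon capacity, within the type $P$, of the channel's confusability graph. Ahlswede showed in 1970 that this problem contains Shannon's zero-error problem. Our theorem gives the reverse reduction. The formula is single-letter whenever $G$ is perfect, in particular for all channels with at most four inputs. It holds for arbitrary state sets and also for classical-quantum channels. It includes the case of finitely many states known to the receiver, where it corrects a formula of Loyka and Charalambous.

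## 1. The problem and the results

### 1.1 Model

An arbitrarily varying channel (AVC) has a finite input alphabet $\mathcal X$, a nonempty state set $\mathcal S$, and an output $\rho_{x,s}$ for each input and state. We treat two cases together.

* In the **classical** case, $\rho_{x,s}$ is a distribution $W(\cdot|x,s)$ on $d$ letters, written as a diagonal matrix.
* In the **classical-quantum** case, $\rho_{x,s}$ is any density matrix on $\mathbb C^d$.

In the classical case every matrix below is diagonal. Hermitian matrices are then random variables, projectors are events, and $\operatorname{tr}\rho O$ is an expectation. Logarithms are natural, $H$ is entropy, and $h_2$ is binary entropy.

For words, put $\rho_{\mathbf x,\mathbf s}=\bigotimes_i\rho_{x_i,s_i}$. A code consists of codewords $c_1,\dots,c_M\in\mathcal X^n$ and a decoder. The decoder is a function of the output word in the classical case, and a measurement in the quantum case. The *maximal error* is the supremum of the error probability over all messages and all $\mathbf s\in\mathcal S^n$. Thus the jammer knows the codeword but not the channel noise. There are no cost constraints.

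Let $M(n,\varepsilon)$ be the largest size of a code with maximal error at most $\varepsilon$.

Let $K_x$ be the closed convex hull of $\{\rho_{x,s}:s\in\mathcal S\}$. For a distribution $P$ on $\mathcal X$ and outputs $v=(v_x)$, define

$$\chi(P,v)=H\Big(\sum_xP(x)v_x\Big)-\sum_xP(x)H(v_x),\qquad I(P)=\min_{v:\ v_x\in K_x}\chi(P,v).$$

Classically, $\chi$ is the mutual information of the channel with rows $v_x$. The function $I$ is continuous.

The *confusability graph* $G$ joins distinct $x,x'\in\mathcal X$ when $K_x\cap K_{x'}\ne\emptyset$. Call a set of words *separated* if any two distinct members $\mathbf x,\mathbf x'$ have a position $i$ with $K_{x_i}\cap K_{x'_i}=\emptyset$. These are the independent sets in the strong powers $G^k$. The Shannon capacity of $G$ is $\Theta(G)=\lim_k\alpha(G^k)^{1/k}$, where $\alpha$ is the independence number.

Let $\alpha_k(Q)$ be the largest size of a separated set of words of length $k$ and type (empirical distribution) $Q$. The capacity of $G$ within $P$, introduced by Csiszár and Körner [8], is

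$$C(G,P)=\lim_{\delta\downarrow0}\ \sup\Big\{\tfrac1k\log\alpha_k(Q):\ k\ge1,\ \|Q-P\|_1\le\delta\Big\}.\tag{1}$$

It is upper semicontinuous by definition. Products of separated sets are separated. Hence $C(G,\cdot)$ is concave, and (1) is unchanged if $k$ is required to exceed any given bound.

### 1.2 Previous results

The AVC was introduced by Blackwell, Breiman and Thomasian [7]. Its capacity is known for randomized codes and for average error [7, 2, 10]. Deterministic codes with maximal error are the remaining case; see [15, 13]. The best results we know are the following.

* Kiefer and Wolfowitz [14] showed that the capacity is positive exactly when $G$ is not complete.
* Ahlswede and Wolfowitz [4] showed that it equals $\max_PI(P)$ for binary outputs.
* Ahlswede [1] showed that $\log\Theta(G)$, for every graph $G$, is the capacity of some AVC.
* Ahlswede [3] showed that the capacity equals $\max_PI(P)$ when $G$ has no edges.
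* Csiszár and Körner [8] proved the general lower bound
$$\max_P\min\{I(P),D(P)\}.\tag{2}$$
Here $D(P)$ is the minimum of $I(X;X')$ over pairs with both marginals $P$ that are almost surely equal or adjacent. This determines the capacity when $D(P)\ge I(P)$ at a maximizer of $I$.
* For classical-quantum channels, Bjelaković, Boche, Janßen and Nötzel [6] proved the positivity criterion.

Loyka and Charalambous [17] stated a solution for states known to the receiver, as a consequence of their general formula for compound channels. That statement is incorrect (Section 5). He and Luo [13] list this case as open.

### 1.3 New results

**Theorem 1.** For every classical or classical-quantum AVC and every $0<\varepsilon<1/2$,

$$\lim_{n\to\infty}\frac1n\log M(n,\varepsilon)\;=\;C\;:=\;\max_P\ \min\{I(P),\,C(G,P)\}.$$

The upper bound is elementary, and we claim no novelty for it. The contribution is achievability.

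The theorem does not evaluate the Shannon capacity of a general graph. By [1], any general formula must contain that quantity. The first corollary shows that it is the only remaining difficulty.

For positive integers $w=(w_x)$, let $G_w$ be obtained by replacing each vertex $x$ by $w_x$ mutually nonadjacent copies. Copies of adjacent vertices are adjacent.

**Corollary 2.** We have

$$C=\max_P\min\Big\{I(P),\ \inf_w\Big[\log\Theta(G_w)-\sum_xP(x)\log w_x\Big]\Big\}.$$

Consequently, the capacity of finite classical AVCs with rational transition probabilities is computable to arbitrary precision if and only if the Shannon capacity of finite graphs is.

**Corollary 3.** Suppose $G$ is perfect, as it always is when $|\mathcal X|\le4$.

(a) The capacity is
$$C=\max\ \min\{I(P_X),\,H(X|U)\},$$
where the maximum is over joint laws of a letter $X$ and an independent set $U$ of $G$ with $X\in U$.

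(b) If also $\bigcap_{x\in Q}K_x\ne\emptyset$ for every clique $Q$, then $C=\max_PI(P)$.

Part (b) applies to every bipartite $G$. So a channel with three inputs has capacity $0$ if $G$ is a triangle, and $\max_PI(P)$ otherwise. Part (b) also contains the results of [3] and [4] quoted above; for binary outputs the $K_x$ are intervals. Section 5 shows that (2) can be strictly suboptimal even with three inputs.

**Corollary 4.** Consider a classical AVC with finitely many states whose receiver knows the state sequence. Join distinct $x,x'$ in $G'$ when $W(\cdot|x,s)=W(\cdot|x',s)$ for some $s$. The capacity is

$$\max_P\ \min\Big\{\min_{P_{S|X}}I(X;Y,S),\ C(G',P)\Big\},\qquad X\sim P.$$

### 1.4 Method and credit

A good code must be separated and must also withstand noise. Random codes withstand noise, but random selection guarantees separation only up to the rate $D(P)$. An optimal separated set has unknown structure and may be a poor code against noise.

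We obtain both properties by placing an independently permuted copy of one separated set at every node of a tree. Two paths are separated in the block where they diverge. After that block they look like independent random words. An exponential-moment estimate shows that one such tree works against all state sequences.

The idea of combining codes of one type through the block of first divergence comes from Gargano, Körner and Vaccaro [12], who used it for families of graphs. Decoding by a list followed by pairwise tests goes back to [3, 8]. We randomize the thresholds so that all tests have nearly certain outcomes, which makes the decoder work for quantum outputs too. Random thresholds serve a related purpose in [5].

## 2. Tools and the converse

We write $\{O\ge t\}$, and similar expressions, for spectral projectors of a Hermitian matrix $O$. The proof of Theorem 1 uses three standard results.

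**Hoeffding's inequality.** Let $\omega=\omega_1\otimes\dots\otimes\omega_n$ be a product of density matrices. Let $O=\sum_iO_i$, where $O_i$ is Hermitian, acts on factor $i$, and has norm at most $\zeta$. Measuring $O$ gives a sum of independent bounded variables, so

$$\operatorname{tr}\omega\,\{|O-\operatorname{tr}\omega O|\ge n\delta\}\le2e^{-n\delta^2/(2\zeta^2)}.\tag{3}$$

**Gao's union bound** [11]. For a density matrix $\omega$ and projectors $E_1,\dots,E_t$,

$$1-\operatorname{tr}(E_t\cdots E_1\,\omega\,E_1\cdots E_t)\le4\sum_i\operatorname{tr}\omega(\mathbb 1-E_i).\tag{4}$$

The left side is the probability that some test fails when the tests are performed in order. Classically, (4) follows from the ordinary union bound.

**The strong converse for a fixed type** (Wolfowitz; Winter [19] in the quantum case). Fix $\varepsilon<1$. Suppose a length-$n$ code for the memoryless channel $x\mapsto v_x$ has maximal error at most $\varepsilon$, and all its codewords have type $P$. Then

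$$\log M\le n\chi(P,v)+o(n),\tag{5}$$

uniformly in $P$ and $v$.

**Proof of the upper bound in Theorem 1.** Take a code with maximal error at most $\varepsilon<1/2$. By multilinearity and continuity, message $j$ is decoded with probability at least $1-\varepsilon$ from every product $\bigotimes_i\omega_i$ with $\omega_i\in K_{c_{j,i}}$.

If two codewords were not separated, one such product would be decoded to each of them with probability above $1/2$. So the code is separated.

Some type $P$ contains $M'\ge M/(n+1)^{|\mathcal X|}$ codewords. By (1), $\log M'\le nC(G,P)$. Applying (5) to a minimizer $v$ in the definition of $I(P)$ gives $\log M'\le nI(P)+o(n)$. Hence $\log M\le nC+o(n)$. ∎

## 3. Achievability

Call a rate *achievable* if codes of that rate exist for all large lengths, with maximal error tending to zero.

### 3.1 Two reductions

*The decoder may use private randomness.* In the quantum case, a mixture of measurements is a measurement. In the classical case, suppose a randomized decoder outputs $j$ with probability $p_j(\mathbf y)$. Replace it by a deterministic decoder that outputs $j$ whenever $p_j(\mathbf y)>1/2$. The new error indicator for message $j$ is at most $2(1-p_j(\mathbf y))$. So the maximal error at most doubles.

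*We may assume that $\mathcal S$ is finite and every $\rho_{x,s}$ is positive definite.* Suppose achievability is proved under this assumption, and take a general channel. For small $\delta>0$, the receiver can apply

$$\mathcal D(\rho)=(1-\delta)\rho+\delta\mathbb 1/d$$

to each output. Work in the affine space of trace-one Hermitian matrices, or diagonal ones in the classical case. Cover the compact convex set $\mathcal D(K_x)$ by finitely many small cubes that meet it, and let $K'_x$ be their convex hull.

If the cubes are small enough, $K'_x$ is a polytope of positive definite density matrices. It contains $\mathcal D(K_x)$ and lies within $3\delta$ of $K_x$ in trace norm. The vertices of these polytopes define an AVC with finitely many states. A code for it, with $\mathcal D$ applied before decoding, is a code for the original AVC.

For small $\delta$, disjoint sets $K_x,K_{x'}$ give disjoint sets $K'_x,K'_{x'}$, so the graph term does not decrease. By uniform continuity of $\chi$, the new information term is at least $I(P)-o(1)$ as $\delta\to0$. This proves the reduction.

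We make this assumption for the rest of Section 3. Put

$$N=|\mathcal X||\mathcal S|,\qquad\Omega_m=\{\rho_{\mathbf x,\mathbf s}:\mathbf x\in\mathcal X^m,\ \mathbf s\in\mathcal S^m\}.$$

Then $|\Omega_m|\le N^m$.

### 3.2 A test for each word

The first lemma is a typicality statement that holds uniformly over state sequences.

**Lemma 5.** Let $\eta>0$. For all sufficiently large $k$ and every type class $T\subset\mathcal X^k$, of type $P$, there are projectors $\Pi_{\mathbf x}$, $\mathbf x\in T$, such that

$$\operatorname{tr}\rho_{\mathbf x,\mathbf s}\Pi_{\mathbf x}\ge1-\eta\qquad(\mathbf x\in T,\ \mathbf s\in\mathcal S^k),\tag{6}$$

$$\frac1{|T|}\sum_{\mathbf x\in T}\Pi_{\mathbf x}\le e^{-k(I(P)-\eta)}\,\mathbb 1.\tag{7}$$

**Proof.** Discard the letters with $P(a)=0$. Given $\mathbf x\in T$ and $\mathbf s$, let $v_a\in K_a$ be the average of $\rho_{a,s_i}$ over the positions where $x_i=a$. The family $v=(v_a)$ depends only on the joint type of $(\mathbf x,\mathbf s)$. So it ranges over a set $\mathcal V$ of size at most $(k+1)^N$.

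Put $\delta=\eta/3$. For every $v\in\mathcal V$ and every $\mathbf x\in T$, define

$$\sigma_v=\sum_aP(a)v_a,\qquad\bar H_v=\sum_aP(a)H(v_a),\qquad v_{\mathbf x}=\bigotimes_iv_{x_i},$$

$$E^v=\{\sigma_v^{\otimes k}\le e^{-k(H(\sigma_v)-\delta)}\},\qquad E^v_{\mathbf x}=\{v_{\mathbf x}\ge e^{-k(\bar H_v+\delta)}\}.$$

Set

$$F_{\mathbf x}=\sum_{v\in\mathcal V}E^vE^v_{\mathbf x}E^v,\qquad\Pi_{\mathbf x}=\{F_{\mathbf x}\ge1/k\}.$$

*Proof of (7).* The standard bound $P^{\otimes k}(T)\ge(k+1)^{-|\mathcal X|}$ gives

$$\frac1{|T|}\sum_{\mathbf x\in T}v_{\mathbf x}\le(k+1)^{|\mathcal X|}\sigma_v^{\otimes k}.$$

By the definitions,

$$\Pi_{\mathbf x}\le kF_{\mathbf x},\qquad E^v_{\mathbf x}\le e^{k(\bar H_v+\delta)}v_{\mathbf x},\qquad E^v\sigma_v^{\otimes k}E^v\le e^{-k(H(\sigma_v)-\delta)}\mathbb 1.$$

Also $H(\sigma_v)-\bar H_v\ge I(P)$. So the left side of (7) is at most $k(k+1)^{N+|\mathcal X|}e^{-k(I(P)-2\delta)}\mathbb 1$. This proves (7) for large $k$.

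*Proof of (6).* Let $\rho=\rho_{\mathbf x,\mathbf s}$, and let $v$ be the family determined by $(\mathbf x,\mathbf s)$. The matrices $-\log\sigma_v^{\otimes k}$ and $-\log v_{\mathbf x}$ are sums of one-letter terms. These terms are uniformly bounded, because the finitely many $\rho_{x,s}$ are positive definite. The means of the two sums under $\rho$ are exactly $kH(\sigma_v)$ and $k\bar H_v$. By (3), there is a sequence $\epsilon_k\to0$, independent of $P,\mathbf x,\mathbf s$, such that

$$\operatorname{tr}\rho(\mathbb 1-E^v)\le\epsilon_k,\qquad\operatorname{tr}\rho(\mathbb 1-E^v_{\mathbf x})\le\epsilon_k.$$

Let $\Gamma=\mathbb 1-\Pi_{\mathbf x}$. Then $\|\Gamma E^vE^v_{\mathbf x}\|^2\le\|\Gamma F_{\mathbf x}\Gamma\|\le1/k$. Insert the identity

$$\mathbb 1=E^vE^v_{\mathbf x}+(\mathbb 1-E^v)+E^v(\mathbb 1-E^v_{\mathbf x})$$

between $\Gamma$ and $\sqrt\rho$. The triangle inequality for the Hilbert–Schmidt norm gives

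$$\sqrt{\operatorname{tr}\rho\Gamma}=\|\Gamma\sqrt\rho\|_2\le k^{-1/2}+2\sqrt{\epsilon_k}.$$

The right side tends to zero. ∎

### 3.3 The tree construction

A *scored alphabet* of length $m$ and value $h$ is a separated set $B\subset\mathcal X^m$, together with Hermitian matrices $\Phi_b$ for $b\in B$, such that

$$\operatorname{tr}\rho_{b,\mathbf s}\Phi_b\ge h\qquad(b\in B,\ \mathbf s\in\mathcal S^m),\tag{8}$$

$$\frac1{|B|}\sum_{b\in B}\operatorname{tr}\omega e^{\Phi_b}\le1\qquad(\omega\in\Omega_m).\tag{9}$$

The score $\Phi_b$ plays the role of an information density that is valid for all state sequences. The next lemma is the main step. It turns an arbitrary separated set into a scored alphabet with almost no loss of rate.

**Lemma 6.** Let $T\subset\mathcal X^k$ be a type class, and let $A\subset T$ be a separated set of size $q$. Suppose the projectors $\Pi_{\mathbf x}$ satisfy (6), and their average over $T$ is at most $\mathbb 1/q$. Then for every $\ell\ge1$ there is a scored alphabet of length $k\ell$ and value

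$$(1-\eta)\,\ell\log q-\log\Lambda,\qquad\text{where }\Lambda=q\,4^\ell(2+k\ell\log N).$$

**Proof.** For every string $u\in A^t$ with $0\le t<\ell$, choose an independent uniformly random permutation $\pi_u$ of the $k$ positions. Assign to each $(a_1,\dots,a_\ell)\in A^\ell$ the word

$$b=(b_1,\dots,b_\ell),\qquad b_t=\pi_{(a_1,\dots,a_{t-1})}\,a_t\in T.$$

Let $B$ be the set of these words.

Suppose two strings first differ at index $t$. Their $t$-th blocks are images of two distinct elements of $A$ under the same permutation, so those blocks are separated. Hence, for every choice of permutations, $B$ is separated and $|B|=q^\ell$.

Define

$$\Phi_b=(\log q)\sum_{t=1}^\ell\Pi_{b_t}^{(t)}-(\log\Lambda)\mathbb 1,$$

where the superscript indicates the block on which a matrix acts. Condition (8), with the stated value, follows from (6). It remains to choose the permutations so that (9) holds.

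Fix $\omega=\omega_1\otimes\dots\otimes\omega_\ell\in\Omega_{k\ell}$, with $\omega_t\in\Omega_k$. For $\mathbf x\in T$, put

$$f_t(\mathbf x)=\frac1q\operatorname{tr}\omega_te^{(\log q)\Pi_{\mathbf x}}=\frac{1+(q-1)\operatorname{tr}\omega_t\Pi_{\mathbf x}}q.$$

Then $0\le f_t\le1$, and the average of $f_t$ over $T$ is at most $2/q$.

Give weights to the nodes of the tree by

$$z(\emptyset)=1,\qquad z(ua)=z(u)f_t(\pi_ua)\quad(u\in A^{t-1},\ a\in A).$$

All weights lie in $[0,1]$. Let $Z_t=\sum_{u\in A^t}z(u)$. The left side of (9) equals $Z_\ell/\Lambda$. Moreover,

$$Z_t=\sum_{u\in A^{t-1}}z(u)Y_u,\qquad Y_u=\sum_{a\in A}f_t(\pi_ua).$$

Condition on the permutations at depths less than $t-1$. This fixes $z(u)$ for all $u\in A^{t-1}$. The corresponding $Y_u$ are independent and lie in $[0,q]$. Each $\pi_ua$ is uniform on $T$, so $\mathbb EY_u\le2$.

We have $e^y\le1+2y$ on $[0,1]$. So, for $0\le\lambda\le1/q$, the conditional expectation of $e^{\lambda Z_t}$ is at most

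$$\prod_{u\in A^{t-1}}\big(1+4\lambda z(u)\big)\le e^{4\lambda Z_{t-1}}.$$

Apply this $\ell$ times, starting from $\lambda=1/(q4^\ell)$. Since $Z_0=1$,

$$\mathbb E\exp\frac{Z_\ell}{q4^\ell}\le e^{1/q}\le e.$$

Markov's inequality gives $\Pr(Z_\ell>\Lambda)\le e^{-1}N^{-k\ell}$. There are at most $N^{k\ell}$ choices of $\omega$. So some choice of permutations satisfies (9) for all of them. ∎

### 3.4 From a scored alphabet to a code

**Lemma 7.** If there is a scored alphabet of length $m$ and value $h>0$, then every rate below $h/m$ is achievable.

**Proof.** Fix $0<R<h$ and put $\gamma=(h-R)/3$. By (8), Jensen's inequality and (9),

$$e^h\le\operatorname{tr}\rho_{b,\mathbf s}e^{\Phi_b}\le|B|.$$

So we can choose $\beta\in(0,1/2)$ with

$$R+h_2(\beta)+\beta\log|B|<\log|B|.\tag{10}$$

Also fix an integer $L$ with $\gamma L>m\log N$. These quantities stay fixed as $n\to\infty$.

**Step 1: the codebook.** Draw $M=\lfloor e^{nR}\rfloor$ independent uniform words $c_j\in B^n$. For $\omega\in\Omega_{mn}$, define

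$$\Psi_j=\sum_{i=1}^n\Phi_{c_{j,i}}^{(i)},\qquad\mu_j(\omega)=\frac1n\operatorname{tr}\omega\Psi_j,\qquad J(\omega)=\{j:\mu_j(\omega)\ge R+\gamma\}.$$

We claim that for some $\kappa>0$, with probability tending to one, every $\omega\in\Omega_{mn}$ satisfies

$$|J(\omega)|\le L,\tag{11}$$

$$\sum_{j\notin J(\omega)}\operatorname{tr}\omega\{\Psi_j\ge n(R+2\gamma)\}\le n^2e^{-\kappa n}.\tag{12}$$

Fix $\omega$. It is a product of $n$ members of $\Omega_m$, so (9) gives

$$\mathbb E\operatorname{tr}\omega e^{\Psi_j}\le1.\tag{13}$$

By Jensen's and Markov's inequalities, $\Pr(j\in J(\omega))\le e^{-n(R+\gamma)}$. These events are independent for different $j$. Hence $\Pr(|J(\omega)|\ge L)\le e^{-n\gamma L}$.

Let $\xi_j$ be the $j$-th term in (12), with $\xi_j=0$ for $j\in J(\omega)$. The $\xi_j$ are independent. By (3), there is $\kappa\in(0,\gamma]$, independent of $\omega$, such that $0\le\xi_j\le e^{-\kappa n}$ for large $n$. By (13) and Markov's inequality, $\sum_j\mathbb E\xi_j\le e^{-2\gamma n}$. Using $e^y\le1+2y$ again,

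$$\mathbb E\exp\Big(e^{\kappa n}\sum_j\xi_j\Big)\le\exp\big(2e^{\kappa n-2\gamma n}\big)\le e^2.$$

So (12) fails with probability at most $e^{2-n^2}$. The claim follows because $N^{mn}(e^{-n\gamma L}+e^{2-n^2})\to0$.

A Hamming ball of radius $\beta n$ in $B^n$ has at most $e^{nh_2(\beta)}|B|^{\beta n}$ points. By (10), the expected fraction of codewords within distance $\beta n$ of another codeword tends to zero. Fix a codebook for which this fraction is at most $1/2$ and the claim holds. Delete those codewords.

At least $M/2$ codewords remain. Their pairwise distances exceed $\beta n$, and (11) and (12) still hold.

**Step 2: pairwise tests.** Distinct $b,b'\in B$ have a position at which the two convex output sets are disjoint. Separate those compact sets strictly by a hyperplane and rescale. This gives a Hermitian matrix $\Delta_{b,b'}$, acting on that position, such that

$$\operatorname{tr}\rho_{b,\mathbf s}\Delta_{b,b'}\ge1,\qquad\operatorname{tr}\rho_{b',\mathbf s}\Delta_{b,b'}\le-1\qquad\text{for all }\mathbf s.$$

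Put $\Delta_{b,b}=0$. For messages $j<j'$, let

$$O_{jj'}=\sum_{i=1}^n\Delta^{(i)}_{c_{j,i},\,c_{j',i}},\qquad\nu_{jj'}(\omega)=\frac1n\operatorname{tr}\omega O_{jj'}.$$

By the distance property, for every state sequence,

$$\nu_{jj'}\ge\beta\ \text{ if $j$ is sent},\qquad\nu_{jj'}\le-\beta\ \text{ if $j'$ is sent}.\tag{14}$$

**Step 3: the decoder.** The decoder draws $\tau$ uniformly from $(R+2\gamma,R+3\gamma)$ and $\theta$ uniformly from $(-\beta,\beta)$. It then performs the following two-outcome projective measurements.

1. For each message $j$ in order, it tests whether $\Psi_j\ge n\tau$. The messages that pass form the list.
2. For each pair $j<j'$ on the list, in lexicographic order, it tests whether $O_{jj'}\ge n\theta$. If so, $j$ wins the comparison. Otherwise $j'$ wins.

It outputs the listed message that wins all its comparisons, if there is one. Otherwise it outputs an arbitrary message.

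**Step 4: the error probability.** Fix the transmitted message $j_0$ and the state sequence. Let $\omega$ be the resulting output, and write $J,\mu_j,\nu_{jj'}$ for the values at $\omega$.

Call $(\tau,\theta)$ *good* if

$$|\tau-\mu_j|\ge n^{-1/3}\quad(j\in J),\qquad|\theta-\nu_{jj'}|\ge n^{-1/3}\quad(j<j'\text{ in }J).$$

By (11), the thresholds fail to be good with probability at most $n^{-1/3}(2L/\gamma+L^2/\beta)$.

Fix good thresholds. Define the *ideal run* of the decoder by answering each test according to its mean under $\omega$. In this run the list is $\{j:\mu_j\ge\tau\}$, which is a subset of $J$. It contains $j_0$, because $\mu_{j_0}\ge h>\tau$ by (8). By (14), $j_0$ wins all its comparisons. So the ideal run outputs $j_0$.

The ideal run specifies a fixed sequence of projectors $E_1,\dots,E_t$, one for each ideal answer. The probability that the decoder follows this run is $\operatorname{tr}(E_t\cdots E_1\omega E_1\cdots E_t)$. To apply (4), we bound $\sum_i\operatorname{tr}\omega(\mathbb 1-E_i)$.

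* The list tests with $j\notin J$ contribute at most $n^2e^{-\kappa n}$ in total, by (12).
* There are at most $L+\binom L2\le L^2$ other tests. Each has its threshold at least $n^{2/3}$ from its mean. By (3), each contributes at most $2e^{-\kappa'n^{1/3}}$, for a constant $\kappa'>0$.

The error probability is therefore at most

$$n^{-1/3}\Big(\frac{2L}\gamma+\frac{L^2}\beta\Big)+4n^2e^{-\kappa n}+8L^2e^{-\kappa'n^{1/3}}.$$

This bound does not depend on the message or the state sequence, and it tends to zero. The codes have length $mn$ and rate tending to $R/m$. Other lengths are handled by padding with fewer than $m$ letters. ∎

### 3.5 Completion of the proof of Theorem 1

There is nothing to prove if $C=0$. Otherwise, fix $P$ and $r$ with

$$0<r<\min\{I(P),C(G,P)\}.$$

Take $\eta\in(0,1)$ with $r+\eta<I(P)$. By (1) and the continuity of $I$, there are arbitrarily large $k$, and types $Q$ of length $k$, such that

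$$I(Q)\ge r+\eta,\qquad\alpha_k(Q)\ge e^{kr}.$$

Choose a separated set of type $Q$ and size $q=\lfloor e^{kr}\rfloor$. The projectors of Lemma 5 have average at most $e^{-kr}\mathbb 1\le\mathbb 1/q$, so Lemma 6 applies. Letting $\ell\to\infty$ and using Lemma 7, every rate below

$$\frac{(1-\eta)\log q-\log4}{k}$$

is achievable. Now let $k\to\infty$ and then $\eta\to0$. Every rate below $r$, and hence every rate below $C$, is achievable. ∎

## 4. Proofs of the corollaries

We need a duality between $C(G,P)$ and ordinary Shannon capacities. Duality of this kind, and the value of $C(G,P)$ for perfect graphs, belong to the theory of graph entropy [9, 18]. We include the short proofs.

For a concave upper semicontinuous function $f$ on the simplex, put $f^*(u)=\max_Q[f(Q)+\langle Q,u\rangle]$. Convex duality gives

$$f(P)=\inf_u\,[f^*(u)-\langle P,u\rangle].\tag{15}$$

The bracket is continuous in $u$, and it is unchanged when a constant is added to all coordinates of $u$. So the infimum may be restricted to $u=\log w$ with positive integers $w_x$.

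**Lemma 8.** For $f=C(G,\cdot)$, we have $f^*(\log w)=\log\Theta(G_w)$.

**Proof.** Take a separated set of length $k$ and type $Q$, and replace its letters by their copies in all possible ways. The result is independent in $G_w^k$. Hence

$$\log\Theta(G_w)\ge\tfrac1k\log\alpha_k(Q)+\langle Q,\log w\rangle.$$

By (1), $\log\Theta(G_w)\ge f^*(\log w)$.

Conversely, take an independent set in $G_w^k$, and consider its words whose projection to $\mathcal X^k$ has type $Q$. For each position and each letter, choose one copy independently and uniformly. Keep the words that use only chosen copies.

Each word is kept with probability $e^{-k\langle Q,\log w\rangle}$. The kept words project injectively onto a separated set. So the number of words with projected type $Q$ is at most

$$\alpha_k(Q)\,e^{k\langle Q,\log w\rangle}\le e^{kf^*(\log w)}.$$

Sum over the polynomially many types and let $k\to\infty$. ∎

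**Proof of Corollary 2.** The formula follows from Theorem 1, Lemma 8 and (15).

Suppose $\Theta$ is computable. Given a finite rational channel, we can find $G$ by linear programming, and $I$ is a computable continuous function. The numbers $\min\{I(Q),k^{-1}\log\alpha_k(Q)\}$ are computable lower bounds with supremum $C$.

For upper bounds, restrict the infimum in the corollary to weights $w_x\le t$. The resulting functions of $P$ are continuous and decrease pointwise with $t$. By compactness, their maxima decrease to $C$. These maxima are computable. Computing both families of bounds until they are close enough approximates $C$ to any precision.

The reverse implication is Ahlswede's construction [1]. Given $G$, let the jammer either deliver the input $x$ or replace it by any edge containing $x$. This AVC has capacity $\log\Theta(G)$. ∎

**Proof of Corollary 3.** If $G$ is perfect, then so is $G_w$, and the vertices of $G_w$ can be partitioned into $\alpha(G_w)$ cliques [16]. Hence $\Theta(G_w)=\alpha(G_w)$.

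(a) Let $g(P)$ be the maximum of $H(X|U)$ over the stated joint laws with $X\sim P$. Conditional entropy is continuous and concave in the joint law, so $g$ is concave and upper semicontinuous. Optimizing the law of $X$ for each value of $U$ gives

$$g^*(\log w)=\max_{U\text{ independent}}\ \log\sum_{x\in U}w_x=\log\alpha(G_w).$$

By Lemma 8 and (15), $g=C(G,\cdot)$. Now apply Theorem 1.

(b) Fix $w$. The clique partition of $G_w$ gives cliques $Q_1,\dots,Q_t$ of $G$, with $t=\alpha(G_w)$, such that each $x$ lies in exactly $w_x$ of them. Choose $\sigma_i\in\bigcap_{x\in Q_i}K_x$.

Given $X=x$, choose an index $V$ uniformly among those with $x\in Q_V$, and output $\sigma_V$. The average output for input $x$ lies in $K_x$. By data processing,

$$I(P)\le I(X;V)\le\log\Theta(G_w)-\langle P,\log w\rangle.$$

Taking the infimum over $w$ gives $I(P)\le C(G,P)$ for every $P$. Theorem 1 then gives $C=\max_PI(P)$. ∎

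**Proof of Corollary 4.** Apply Theorem 1 to the channel with output $(y,s)$. The set $K_x$ consists of the laws $Q(s)W(y|x,s)$, where $Q$ is any distribution on $\mathcal S$. This gives the stated information term. Two such laws, for inputs $x$ and $x'$, coincide exactly when they have the same $Q$ and the rows for $x$ and $x'$ agree at every state in its support. So the confusability graph is $G'$. ∎

## 5. Examples

### The bound (2) is not tight for three inputs

Consider the channel with three outputs and the following rows.

| Input | State 1 | State 2 |
|---|---|---|
| $0$ | $(1,0,0)$ | $(\frac12,0,\frac12)$ |
| $1$ | $(0,1,0)$ | $(0,\frac12,\frac12)$ |
| $*$ | $(1,0,0)$ | $(0,1,0)$ |

Its graph is a path with middle vertex $*$. By Corollary 3(b), $C=\max_PI(P)$.

The jammer can produce the rows $(\frac12,0,\frac12)$, $(0,\frac12,\frac12)$ and $(\frac12,\frac12,0)$. Hence $I(P)\le\log\frac32$, with strict inequality unless $P$ is uniform. Each output is possible for only two inputs, so $I(P)\ge\log3-\log2$ at the uniform distribution. Therefore

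$$C=\log\tfrac32.$$

Now give mass $2/9$ to each of $(0,0)$ and $(1,1)$, and mass $1/9$ to each of the five ordered pairs containing $*$. This coupling shows that

$$D(\text{uniform})\le\tfrac49\log2<\log\tfrac32.$$

The function $D(P)=2H(P)-\max H(X,X')$ is a difference of concave functions, so it is continuous at the uniform distribution. Thus (2) is strictly below the capacity.

### The formula of Loyka and Charalambous

Theorem 1 of [17] asserts that the capacity of any compound channel with receiver state information is the supremum of its compound inf-information rate, under maximal as well as average error. From this, [17] derives the AVC capacity $\max_P\min_sI(X;Y|s)$.

Take $\mathcal X=\mathcal S=\{1,2,3\}$. Let the output be $1$ if $x=s$ and $0$ otherwise. Under independent uniform inputs, the law of the information density does not depend on the state sequence. Its normalized value converges in probability to $h_2(1/3)>0$. So both formulas give a positive capacity.

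However, any two inputs give the same output under the third state. The graph $G'$ is complete, and the maximal-error capacity is zero. He and Luo [13] also observed that the maximal-error capacity can vanish in this setting while the average-error capacity is positive.

The error in [17] is in the proof of its compound Feinstein lemma. When the greedy construction stops, every input word has some bad state. The proof then assumes that one state is bad for all input words. Corollary 4 gives the correct AVC capacity.

### The range $\varepsilon<1/2$ is sharp

Use the last channel with the state known to the receiver, and append an independent fair bit to each output. The graph is still complete, so $C=0$.

Three independent uniform ternary words fail to have a position where all three differ with probability $(7/9)^n$. So there are codes of positive rate in which every three codewords have such a position. For such a code, at most two codewords are consistent with what the receiver sees. Choosing between them with a fair output bit gives maximal error at most $1/2$. Hence Theorem 1 does not extend to $\varepsilon=1/2$.

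## References

1. R. Ahlswede, A note on the existence of the weak capacity for channels with arbitrarily varying channel probability functions and its relation to Shannon's zero error capacity, *Ann. Math. Statist.* 41 (1970), 1027–1033.
2. R. Ahlswede, Elimination of correlation in random codes for arbitrarily varying channels, *Z. Wahrsch. Verw. Gebiete* 44 (1978), 159–175.
3. R. Ahlswede, A method of coding and an application to arbitrarily varying channels, *J. Combin. Inform. System Sci.* 5 (1980), 10–35.
4. R. Ahlswede and J. Wolfowitz, The capacity of a channel with arbitrarily varying channel probability functions and binary output alphabet, *Z. Wahrsch. Verw. Gebiete* 15 (1970), 186–194.
5. C. Bădescu and R. O'Donnell, Improved quantum data analysis, *Proc. STOC*, 2021.
6. I. Bjelaković, H. Boche, G. Janßen and J. Nötzel, Arbitrarily varying and compound classical-quantum channels and a note on quantum zero-error capacities, arXiv:1209.6325.
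7. D. Blackwell, L. Breiman and A. J. Thomasian, The capacities of certain channel classes under random coding, *Ann. Math. Statist.* 31 (1960), 558–567.
8. I. Csiszár and J. Körner, On the capacity of the arbitrarily varying channel for maximum probability of error, *Z. Wahrsch. Verw. Gebiete* 57 (1981), 87–101.
9. I. Csiszár, J. Körner, L. Lovász, K. Marton and G. Simonyi, Entropy splitting for antiblocking corners and perfect graphs, *Combinatorica* 10 (1990), 27–40.
10. I. Csiszár and P. Narayan, The capacity of the arbitrarily varying channel revisited: positivity, constraints, *IEEE Trans. Inform. Theory* 34 (1988), 181–193.
11. J. Gao, Quantum union bounds for sequential projective measurements, *Phys. Rev. A* 92 (2015), 052331.
12. L. Gargano, J. Körner and U. Vaccaro, Capacities: from information theory to extremal set theory, *J. Combin. Theory Ser. A* 68 (1994), 296–316.
13. D. He and Y. Luo, Arbitrarily varying wiretap channel with state sequence known or unknown at the receiver, arXiv:1712.00764.
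14. J. Kiefer and J. Wolfowitz, Channels with arbitrarily varying channel probability functions, *Inform. Control* 5 (1962), 44–54.
15. A. Lapidoth and P. Narayan, Reliable communication under channel uncertainty, *IEEE Trans. Inform. Theory* 44 (1998), 2148–2177.
16. L. Lovász, Normal hypergraphs and the perfect graph conjecture, *Discrete Math.* 2 (1972), 253–267.
17. S. Loyka and C. D. Charalambous, A general formula for compound channel capacity, arXiv:1604.01434.
18. K. Marton, On the Shannon capacity of probabilistic graphs, *J. Combin. Theory Ser. B* 57 (1993), 183–195.
19. A. Winter, Coding theorem and strong converse for quantum channels, *IEEE Trans. Inform. Theory* 45 (1999), 2481–2485.
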